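\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uncountable spectra of the $p$-Laplacian]{Uncountable spectra and nodal sets of the Dirichlet $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p>2$ and every $n\geq2$, we construct a bounded domain in $\R^n$ on which the Dirichlet spectrum of the $p$-Laplacian contains a Cantor set. Hence this spectrum need not be discrete, and no sequence of variational eigenvalues exhausts it in general. The proof uses a weighted Poincar\'e inequality for sign-changing solutions in the plane and the Poincar\'e--Miranda theorem. The estimate behind that inequality also shows that nodal sets of planar eigenfunctions have measure zero for all $1<p<\infty$, which gives Courant's theorem for the $p$-Laplacian in the plane.
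\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Notation}

Let $1<p<\infty$ and let $\Omega\subset\R^n$ be a bounded domain, that is, a bounded connected open set. We denote by $\Spec_p(\Omega)$ the set of all $\lambda$ for which
\begin{equation}\label{eigen}
-\Div(|\nabla u|^{p-2}\nabla u)=\lambda|u|^{p-2}u
\end{equation}
has a nonzero weak solution $u\in W^{1,p}_0(\Omega)$.

In the plane, we also consider the equation
\begin{equation}\label{eq}
-\Div(\sigma|\nabla u|^{p-2}\nabla u)=\sigma V|u|^{p-2}u,
\end{equation}
where $\sigma>0$ is smooth, $\|\log\sigma\|_{C^2}\leq\Lambda$ and $\|V\|_\infty\leq\Lambda$. The weight $\sigma$ serves to treat domains of revolution. Weak solutions have locally H\"older continuous gradients, with interior estimates \cite{DiB,To}. Near a point where $\nabla u\neq0$, the equation is uniformly elliptic and $u$ is of class $W^{2,2}$. We write
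$$P_u=\max(|u|,|\nabla u|).$$
Unless stated otherwise, capacity means $H^1$ capacity. The index of a quadratic form is the maximal dimension of a subspace on which it is negative definite.

\subsection{The spectrum of the $p$-Laplacian}

The set $\Spec_p(\Omega)$ is closed, its first element is simple and isolated, and minimax principles produce sequences of eigenvalues tending to infinity. If $p=2$ or $n=1$, such a sequence is the whole spectrum. It is a long-standing problem whether the same holds in general, or at least whether the spectrum is always discrete or countable (see \cite{L}). Poliquin \cite{Po} recalls this problem when he bounds the nodal extrema of eigenfunctions of \eqref{eigen} without assuming that the eigenvalue is variational.

Negative results are known for modified problems. Binding and Rynne \cite{BR} and Dr\'abek and Tak\'a\v{c} \cite{DT} found eigenvalues outside the Lyusternik--Schnirelmann sequence for periodic and Neumann problems with a potential. Brasco and Franzina \cite{BF} obtained a non-discrete spectrum for a sub-homogeneous equation on a set with infinitely many components. For \eqref{eigen} itself, the closest result known to us is a recent preprint of Bobkov \cite{Bo}, which we quote from memory. It gives an eigenvalue outside the Lyusternik--Schnirelmann sequence on certain rectangles, for $p>2$ close to $2$. To our knowledge, discreteness and countability have remained open. Our main result shows that both fail.

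\begin{theorem}\label{main}
Let $p>2$ and $n\geq2$. There exists a bounded domain $\Omega\subset\R^n$ such that $\Spec_p(\Omega)$ contains a Cantor set.
\end{theorem}

In particular, every sequence of eigenvalues of this domain, however it is defined, misses uncountably many eigenvalues in a bounded interval.

For $n=2$, the domain is a rectangle from which we remove finitely many arcs and a sequence of closed discs. These sets are pairwise disjoint, and the discs accumulate only on one of the arcs. For $n\geq3$, we rotate a planar domain of this kind.

The proof exploits the fact that, for $p>2$, a point of the plane has positive $p$-capacity but zero capacity for the linearized equation. Removing finitely many points from the nodal line of an eigenfunction changes neither the eigenfunction nor its Morse index. For the nonlinear problem, however, many such points act almost like a whole arc. We reduce the eigenvalue problem locally to finding the zeros of a function of one variable, and we use this discrepancy to split any zero at which that function is maximal into two such zeros. The splitting is then repeated along a binary tree.

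\begin{remark}
We do not settle the problem for $1<p<2$, nor for domains with smooth boundary.
\end{remark}

\subsection{Nodal sets in the plane}

A second question recalled in \cite{Po} is whether the nodal set of an eigenfunction can have interior points. We answer it in dimension two.

\begin{theorem}\label{ucp}
Let $1<p<\infty$ and let $u\not\equiv0$ solve \eqref{eq} in a connected open subset of $\R^2$. Then $\{u=0,\ \nabla u=0\}$ has capacity zero. In particular, the nodal set of $u$ has measure zero.
\end{theorem}

Unique continuation for planar $p$-harmonic functions is classical \cite{Al,Ma}. For $p\leq2$, it also follows for \eqref{eq} from the linear theory of Bers and Nirenberg \cite{BN}, since the equation can be put in non-divergence form with bounded coefficients. For $p>2$, that form contains the singular term $V|u|^{p-2}u|\nabla u|^{2-p}$, and we are not aware of an earlier proof.

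Let $\lambda_k$ be the infimum, over odd continuous images of $S^{k-1}$ in $W_0^{1,p}(\Omega)\setminus\{0\}$, of the maximum of the Rayleigh quotient. Dr\'abek and Robinson \cite{DR} proved that an eigenfunction for $\lambda_k$, $k\geq2$, has at most $2k-2$ nodal domains. They also proved that it has at most $k$ if nodal sets of eigenfunctions have empty interior. Thus we obtain Courant's bound:

\begin{corollary}
Let $1<p<\infty$ and let $\Omega\subset\R^2$ be a smooth bounded domain. Every eigenfunction associated to $\lambda_k$ has at most $k$ nodal domains.
\end{corollary}

\subsection{A weighted Poincar\'e inequality}

To linearize \eqref{eigen}, one has to control $\int|u|^{p-2}\varphi^2$ by the degenerate energy $\int|\nabla u|^{p-2}|\nabla\varphi|^2$. Damascelli and Sciunzi \cite{DS} proved inequalities of this type when the right-hand side of the equation is positive. The following one allows any nodal set, and its constants depend neither on the solution nor on the domain.

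\begin{theorem}\label{poinc}
Let $p>2$ and $\eps>0$. There exist $\delta>0$ and $C_\eps$, depending only on $p,\Lambda,\eps$, with the following property. Let $u$ solve \eqref{eq} in an open set $\Omega\subset\R^2$, with $V\geq1/\Lambda$, and let $U\subset\Omega$ be measurable with $|\Omega\setminus U|\leq\delta$. Then, for all $\varphi\in C_c^\infty(\Omega)$,
$$\int_\Omega P_u^{p-2}\varphi^2\leq\eps\int_\Omega|\nabla u|^{p-2}|\nabla\varphi|^2+C_\eps\int_U|\nabla u|^{p-2}\varphi^2.$$
\end{theorem}

\subsection{Structure of the paper}

In Section \ref{S2}, we prove Theorems \ref{ucp} and \ref{poinc}, which both follow from one estimate on the Hessian. In Section \ref{S3}, we construct an eigenfunction with a simple degeneracy, reduce the problem near it to one variable, and prove Theorem \ref{main}.

\section{Proofs of Theorems \ref{ucp} and \ref{poinc}}\label{S2}

Throughout this section, $u$ solves \eqref{eq} in $\Omega\subset\R^2$, and $\chi$ is a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<\alpha\leq p$, we set
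$$r=|\nabla u|,\quad \xi=\frac r{|u|},\quad h=\frac{|D^2u|}r,\quad m=2p-2,\quad a=r^\alpha\min(1,\xi)^m,$$
with $a=h=0$ where $r=0$.

We shall use the following fact, which is proved by considering $(F-\tau)_+$ and letting $\tau\to0$. If $F\geq0$ is continuous, belongs to $H^1_{loc}(\{F>0\})$, and $1_{\{F>0\}}\nabla F\in L^2_{loc}(\Omega)$, then $F\in H^1_{loc}(\Omega)$.

\subsection{An estimate on the Hessian}

The next proof is a weighted version of Bernstein's classical use of the Jacobian of $\nabla u$.

\begin{lemma}\label{hess}
There exists $C=C(p,\Lambda)$ such that, for all $\varphi\in C_c^\infty(\Omega)$,
$$\alpha^2\int ah^2\varphi^2\leq C\int r^\alpha(\varphi^2+|\nabla\varphi|^2).$$
\end{lemma}

\begin{proof}
On $\{r>0\}$, the equation reads $\tr(BD^2u)=G$, where
$$B=\mathrm{Id}+(p-2)r^{-2}\nabla u\otimes\nabla u,\qquad |G|\leq Cr(1+\xi^{1-p}).$$
Since the matrices are $2\times2$, we have
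$$c|D^2u|^2\leq\tr\big((BD^2u)^2\big)=G^2-2(p-1)\det D^2u.$$
With $J=r^{-2}\det D^2u$, this gives
\begin{equation}\label{point}
h^2\leq-C_1J+C(1+\xi^{-m}).
\end{equation}
Let $\vartheta$ be the polar angle of $\nabla u$. The form $d\vartheta$ is closed on $\{r>0\}$, and
$$|d\vartheta|\leq h,\qquad d\log r\wedge d\vartheta=J\,dx\wedge dy.$$
Put $a_\tau=a\chi(r/\tau)$ and $\beta=\alpha+m1_{\{\xi<1\}}$. Then
$$da_\tau=(\beta a_\tau+e_\tau)\,d\log r-m1_{\{\xi<1\}}a_\tau\,d\log|u|,$$
where $0\leq e_\tau\leq Ca$ and $\big|d\log|u|\big|=\xi$. By Stokes' formula, $\int d(a_\tau\varphi^2)\wedge d\vartheta=0$. We multiply \eqref{point} by $(\beta a_\tau+e_\tau)\varphi^2$, integrate, and use this identity together with $a(1+\xi^{-m})\leq2r^\alpha$. We get
$$\int\beta a_\tau h^2\varphi^2\leq C\int r^\alpha\varphi^2+C\int_{\{\xi<1\}}a_\tau h\varphi^2+C\int a_\tau h|\varphi||\nabla\varphi|.$$
Now $\beta\geq\alpha$ everywhere and $\beta\geq m$ on $\{\xi<1\}$. By Young's inequality, the left-hand side is at most $C\int r^\alpha(\varphi^2+\alpha^{-1}|\nabla\varphi|^2)$. It remains to let $\tau\to0$.
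\end{proof}

\subsection{Proof of Theorem \ref{ucp}}

Write $P=P_u$. On $\{P>0\}$, we have $|\nabla P^{\alpha/2}|\leq\alpha\sqrt a\,h$ where $r\geq|u|$, and $|\nabla P^{\alpha/2}|\leq\alpha P^{\alpha/2}$ where $r<|u|$. By Lemma \ref{hess}, the functions $P^{\alpha/2}$ are bounded in $H^1_{loc}(\Omega)$ as $\alpha\to0$. Their limit $1_{\{P>0\}}$ therefore lies in $H^1_{loc}(\Omega)$. It is thus constant almost everywhere, and the constant is $1$ since $u\not\equiv0$.

Let $Z\subset\{P=0\}$ be compact and let $\varphi\in C_c^\infty(\Omega)$ be equal to $1$ on $Z$. The continuous functions $\varphi(1-P^{\alpha/2})$ equal $1$ on $Z$ and tend weakly to $0$ in $H^1$. Suitable convex combinations tend to $0$ strongly, so $Z$ has capacity zero. The rest of the nodal set is a union of $C^1$ curves. \qed

\subsection{Proof of Theorem \ref{poinc}}

Take $\alpha=p-2$ and let $E=\int r^{p-2}(\varphi^2+|\nabla\varphi|^2)$. Since $|\nabla\sqrt a|\leq C\sqrt a\,(h+1)$, Lemma \ref{hess} gives
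\begin{equation}\label{H1}
\sqrt a\,\varphi\in H^1_0(\Omega),\qquad\|\sqrt a\,\varphi\|_{H^1(\R^2)}^2\leq CE.
\end{equation}
Let $\psi=\varphi\,(1-\chi(2\xi))\,\chi(|u|/\tau)$. This is a bounded $H^1$ function with compact support in $\{u\neq0\}$, and it vanishes where $\xi\geq1$. On its support, $|\nabla\chi(|u|/\tau)|\leq C$ and $r^{p-2}|\nabla\chi(2\xi)|^2\leq Ca(h^2+1)$. Hence $\int r^{p-2}|\nabla\psi|^2\leq CE$. Testing \eqref{eq} with $\psi^2/u$, we find
$$\int|u|^{p-2}\psi^2\leq C\int r^{p-2}\xi|\psi||\nabla\psi|\leq C\eps E+\frac C\eps\int_{\{\xi\leq1\}}r^{p-2}\xi^2\varphi^2.$$
We use $\xi^2\leq\eps^2+C_\eps\xi^m$ and let $\tau\to0$. This bounds the integral of $P_u^{p-2}\varphi^2$ over $\{\xi\leq1/2\}$. On $\{\xi\geq1/2\}$, we have $P_u^{p-2}\leq Ca$. Therefore,
$$\int P_u^{p-2}\varphi^2\leq C\eps E+C_\eps\int a\varphi^2.$$
By \eqref{H1} and the embedding $H^1(\R^2)\subset L^4(\R^2)$,
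$$\int a\varphi^2\leq\int_Ur^{p-2}\varphi^2+C\delta^{1/2}E.$$
We choose $\delta$ with $C_\eps\delta^{1/2}\leq\eps$. For small $\eps$, the term $C\eps\int r^{p-2}\varphi^2$ is absorbed by the left-hand side, and the result follows after renaming $\eps$. \qed

\subsection{Critical points off the nodal set}

We also need a local version of an estimate from \cite{DS}. We include its proof in order to have uniform constants.

\begin{lemma}\label{crit}
Let $p>2$ and suppose that $-\Div(\sigma|\nabla u|^{p-2}\nabla u)=\sigma F$ in the disc $B_2$, with $F\geq1/M$ and $|F|+|\nabla F|+|\nabla u|\leq M$. Then $\int_{B_1}|\nabla u|^{3/2-p}\leq C(p,\Lambda,M)$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$, and let $T(r)=r^{-1/2}\chi(r/\tau)$. We differentiate the equation on $\{r>0\}$, test with $\psi^2T(r)\partial_iu$, and sum over $i$. Since $rT'\geq-T/2$, we get
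$$\int\psi^2Tr^{p-2}|D^2u|^2\leq C\int|\psi|Tr^{p-1}|D^2u|+C.$$
Hence $\int_{\{r>0\}}\psi^2r^{p-5/2}|D^2u|^2\leq C$. Next, let $Y=\int\psi^2\max(r,\tau)^{3/2-p}$. Testing the equation with the integrand of $Y$ gives
$$Y\leq C+C\int_{\{r>\tau\}}\psi^2r^{-1/2}|D^2u|\leq C+CY^{1/2}.$$
So $Y\leq C$, and we let $\tau\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

\subsection{The second variation}

Fix $p>2$ and $n\geq2$. For a large $L$ to be chosen, let
$$D=(-1,1)\times(L,2L),\qquad\A=\{0\}\times(L,2L),\qquad\sigma=(y/L)^{n-2}.$$
From now on, integrals over planar sets are taken with respect to $\sigma\,dx\,dy$.

Functions in $W_0^{1,p}(D)$ are H\"older continuous. For compact $K\subset D$, we put
$$X_K=\{v\in W^{1,p}_0(D):v=0\text{ on }K\}=W^{1,p}_0(D\setminus K).$$
Convergence of compact sets is meant in the Hausdorff metric. If $K_j\to K$, then weak limits of elements of $X_{K_j}$ lie in $X_K$, and each function in $C_c^\infty(D\setminus K)$ lies in $X_{K_j}$ for large $j$.

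The Rayleigh quotient $R(v)=\int|\nabla v|^p/\int|v|^p$ is of class $C^2$ on $W_0^{1,p}(D)\setminus\{0\}$. With $A(\zeta)=|\zeta|^{p-2}\mathrm{Id}+(p-2)|\zeta|^{p-4}\zeta\otimes\zeta$, we define
\begin{align*}
Q_w(\varphi)&=\int A(\nabla w)\nabla\varphi\cdot\nabla\varphi-(p-1)R(w)\int|w|^{p-2}\varphi^2,\\
\|\varphi\|_w^2&=\int|\nabla w|^{p-2}|\nabla\varphi|^2+\int P_w^{p-2}\varphi^2.
\end{align*}
If $w$ is a critical point of $R$ on $X_K$, then the Hessian of $R$ at $w$ is a positive multiple of $Q_w$, and $Q_w(w,\cdot)=0$ on $X_K$.

Let $u_0$ be the positive minimizer of $R$ on the right half of $D$, with zero boundary values, extended as an odd function of $x$. It solves \eqref{eq} in $D$ with $V=\lambda_0:=R(u_0)$. By reflection, $\nabla u_0$ is bounded. By Hopf's lemma \cite{Va}, it does not vanish on $\partial D\cup\A$, except at the six vertices of the two halves of $D$. Near all other points of $\partial D\cup\A$, the function $u_0$ is $C^2$. We write $Q=Q_{u_0}$ and $\rho=|\nabla u_0|^{p-2}$.

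A \emph{slit} is a finite union of closed segments of $\A$. If $S$ is a slit or $S=\A$, let $\HH_S$ be the space of $\varphi\in W^{1,1}_{loc}(D)$ with $\|\varphi\|_{u_0}<\infty$ whose trace on $\partial D\cup S$ is zero. It is a Hilbert space, because $1/\rho\in L^1_{loc}(D)$ by Lemma \ref{crit}.

\begin{lemma}\label{dense}
For every finite set $F$, the space $C_c^\infty(D\setminus(S\cup F))$ is dense in $\HH_S$.
\end{lemma}

\begin{proof}
By truncation, we may assume that $\varphi$ is bounded. Since $\rho$ is bounded, logarithmic cutoffs make $\varphi$ vanish near $F$, the six vertices and the endpoints of $S$. Near the remaining points of $\partial D\cup\A$, the norm is equivalent to that of $H^1$ and the statement is classical. By a partition of unity, we are left with a function compactly supported in $\{u_0\neq0\}$.

Ara\'ujo, Teixeira and Urbano \cite{ATU} proved that, for $p>2$, a function in the plane with bounded $p$-Laplacian is locally $C^{1,1/(p-1)}$. This applies to $u_0$. We claim that, on small discs $B'$ near the support of $\varphi$,
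\begin{equation}\label{A2}
\sup_{B'}\rho\cdot\frac1{|B'|}\int_{B'}\rho^{-1}\leq C.
\end{equation}
Let $B'$ have center $z$ and radius $s$. If $|\nabla u_0(z)|\geq C's^{1/(p-1)}$ with $C'$ large, then $\rho$ is comparable to a constant on $B'$. Otherwise, we apply Lemma \ref{crit} to $s^{-p/(p-1)}|u_0|(z+s\,\cdot)$. This proves \eqref{A2}. By the Cauchy--Schwarz inequality, \eqref{A2} implies that mollifiers are uniformly bounded on $L^2(\rho)$. Hence the mollifications of $\varphi$ converge to $\varphi$.
\end{proof}

\begin{lemma}\label{picone}
The form $Q$ is nonnegative on $\HH_\A$, and vanishes there only on functions that are multiples of $u_0$ on each half of $D$. Moreover, $L$ can be chosen so that $Q$ has index at least $2$ on $\HH_\emptyset$.
\end{lemma}

\begin{proof}
Since $Q(u_0,\cdot)=0$, we have Picone's identity
$$Q(\varphi)=\int u_0^2\,A(\nabla u_0)\nabla\frac\varphi{u_0}\cdot\nabla\frac\varphi{u_0},\qquad\varphi\in C_c^\infty(D\setminus\A).$$
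By Lemma \ref{dense} and Fatou's lemma, the inequality $\geq$ holds on $\HH_\A$. This gives the first assertion.

Let $(\lambda_\infty,U)$ be the first Dirichlet eigenpair of the $p$-Laplacian on $(0,1)$, with $U$ extended oddly. The corresponding form $q$ on $(-1,1)$ satisfies $q(|U|)=0$ and $q(|U|,\zeta)=-2(p-1)U'(0)^{p-1}\zeta(0)$. So $q(\zeta)<0$ for some $\zeta\in C_c^\infty(-1,1)$. For the function $U(x)$ on $(-1,1)\times(0,M)$, without weight, the second variation at $\zeta(x)\theta(y)$ equals
$$q(\zeta)\int\theta^2\,dy+C\int\theta'^2\,dy.$$
Fix $M$ so large that it is negative definite on a two-dimensional space of functions $\theta\in C_c^\infty(0,M)$.

Let $L\to\infty$ through multiples of $M$. Test functions $U(x)\theta(y/L)$ show that $\lambda_0\to\lambda_\infty$. The integral of $|\nabla u_0|^p-\lambda_\infty|u_0|^p$ over each horizontal line is nonnegative. Hence, on some horizontal strip of height $M$, its integral is $o(1)$ times that of $|u_0|^p$. We translate this strip and normalize $u_0$ and $\sigma$ on it. Any weak limit $v$ satisfies $\|\nabla v\|_p^p\leq\lambda_\infty\|v\|_p^p$. Thus $v$ is a nonzero multiple of $U(x)$, and the convergence is strong in $W^{1,p}$. The second assertion follows.
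\end{proof}

We fix such an $L$. By Theorem \ref{poinc} with $U=\emptyset$, every sufficiently small disc $B$ has the following property. If $w$ solves \eqref{eq} in $D\setminus K$, and if $V$ and $R(w)$ take values in $[\lambda_0/2,2\lambda_0]$, then
\begin{equation}\label{small}
Q_w(\varphi)\geq c\|\varphi\|_w^2\qquad\text{for all }\varphi\in C_c^\infty(B\setminus K).
\end{equation}

\subsection{A slit with a simple degeneracy}

\begin{proposition}\label{slit}
There exist a slit $S_*=S_0\cup W\cup T$, made of three disjoint segments, and an open disc $B\supset T$ with the following properties.
\begin{enumerate}
\item The disc $B$ satisfies \eqref{small}, and $\overline B\subset\{\nabla u_0\neq0\}\cap D\setminus(S_0\cup W)$.
\item The kernel of $Q$ on $\HH_{S_*}$ is spanned by $u_0$ and a function $\varphi_0$ that is positive on $\overline B\setminus T$.
\item The index of $Q$ on $\HH_{S_*}$ is finite, and it increases if $W$ is replaced by any shorter concentric segment.
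\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{poinc}, Lemma \ref{dense} and Rellich's theorem on compact subsets of $\{\nabla u_0\neq0\}$, the space $\HH_S$ embeds compactly in $L^2(P_{u_0}^{p-2})$. On functions that are odd in $x$, the form $Q$ is nonnegative with kernel $\R u_0$. Let $\nu_1(S)\leq\nu_2(S)\leq\cdots$ be its eigenvalues on even functions, relative to $L^2(P_{u_0}^{p-2})$.

These eigenvalues increase with $S$. They are continuous in the endpoints of the segments, including when a segment shrinks to a point and disappears, or fills $\A$. Indeed, Lemma \ref{dense} gives upper semicontinuity, and zero traces pass to weak limits. For the same reason, normalized eigenfunctions subconverge to eigenfunctions. By elliptic estimates, they do so in $C^1$ on compact subsets of $\{\nabla u_0\neq0\}\cap D\setminus S$.

An even nonzero element of the kernel for a slit $S$ cannot vanish on all of $\A$. Otherwise it would be a multiple of $|u_0|$, which is not $C^1$ across $\A\setminus S$.

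\emph{Step 1.} Let $k\geq2$ be the index for $S=\emptyset$, and let $S(d)$ be the segment of length $d$ centered in $\A$. Since $\nu_k(\emptyset)<0<\nu_k(\A)$, the function $\nu_k(S(d))$ has a first zero $d_0\in(0,L)$.

We claim that $\nu_{k+1}(S(d_0))>0$. If not, some nonzero even $\varphi\in\HH_{S(d_0)}$ with $Q(\varphi)\leq0$ is orthogonal to the first $k$ eigenfunctions for $S=\emptyset$. It then lies in the kernel for $S=\emptyset$. Being even, it has zero Cauchy data on $S(d_0)$. Near $\A$, it solves a linear elliptic equation with Lipschitz leading coefficients. By unique continuation for such equations, it vanishes on $\A$, a contradiction.

\emph{Step 2.} Let $d\uparrow d_0$ and $\kappa=-\nu_k(S(d))$, so that $\kappa\to0^+$. Let $\phi_1,\dots,\phi_k$ be the first eigenfunctions for $S(d)$. Along a subsequence, $|\phi_k|\geq c$ near some point $z\in\A\setminus S(d_0)$. Let $W(e)$ be the segment of length $e$ centered at $z$.

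The combinations of $\phi_1,\dots,\phi_k$ that vanish at $z$ form a space of dimension $k-1$. Cutting them off at distance $\kappa$ from $z$ gives
$$\nu_{k-1}(S(d)\cup W(\kappa))<0,$$
since, for a normalized combination, $Q$ is at most $-\kappa+C\kappa^2$ after the cutoff.

Now let $\varphi\neq0$ be even, vanish on $S(d)\cup W(\kappa)$, and be orthogonal to $\phi_1,\dots,\phi_{k-1}$. Write $\varphi=\gamma\phi_k+\psi$ with $\psi$ orthogonal to $\phi_k$. By Step 1, $Q(\psi)\geq c\|\psi\|_{u_0}^2$. We have $|\psi|\geq c|\gamma|$ on $W(\kappa)$, so the $L^4$ trace inequality gives $\|\psi\|^2_{u_0}\geq c\kappa^{1/2}\gamma^2$. Hence $Q(\varphi)=-\kappa\gamma^2+Q(\psi)>0$ for small $\kappa$. This shows that $\nu_k(S(d)\cup W(\kappa))>0$.

Fix such a $d$ and put $S_0=S(d)$. Let $e_0\in(0,\kappa)$ be the first zero of $\nu_k(S_0\cup W(e))$. For $S_0\cup W(e_0)$, we have $\nu_{k-1}<0=\nu_k<\nu_{k+1}$.

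\emph{Step 3.} With a suitable sign, the $k$-th eigenfunction for this slit is positive on the closure of a disc $B$ that is centered on $\A$ and satisfies (1) with $W=W(e_0)$. Let $T$ be a short segment of $\A$ with the same center. Let $e_T\leq e_0$ be the first zero of $\nu_k(S_0\cup W(e)\cup T)$. As $T$ shrinks, $e_T\to e_0$.

Therefore, for $T$ short enough and $W=W(e_T)$, we still have $\nu_{k-1}<0=\nu_k<\nu_{k+1}$, and the $k$-th eigenfunction $\varphi_0$ is positive on $\partial B$. By \eqref{small} and the strong maximum principle, it is positive on $\overline B\setminus T$. Property (3) holds because $e_T$ is the first zero.
\end{proof}

\subsection{A compactness lemma}

By Lemma \ref{dense}, there is a space $N\subset C_c^\infty(D\setminus S_*)$ on which $Q$ is negative definite and whose dimension is the index of $Q$ on $\HH_{S_*}$. Let $N^\perp$ denote its $Q$-orthogonal complement. Then
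\begin{equation}\label{kernel}
\varphi\in\HH_{S_*}\cap N^\perp,\quad Q(\varphi)\leq0\quad\Longrightarrow\quad\varphi\in\R u_0+\R\varphi_0.
\end{equation}
Choose $\omega_0,\omega_1\in C_c^\infty(D\setminus\A)$ such that the functionals $\ell_i(v)=\int\omega_iv$ vanish on $N$ and are dual to $(u_0,\varphi_0)$. Choose also $\zeta_0,\zeta_1\in C_c^\infty(D\setminus\A)$ dual to $(\ell_0,\ell_1)$.

Let $S^\eta$ be the slit obtained from $S_*$ by shortening $W$ by $\eta$ at each end. We call a compact set $K$ \emph{admissible} if
$$S^\eta\subset K\subset S_*\cup\{\dist(\cdot,T)\leq\eta\}.$$
Admissible sets form a compact family, and they tend to $S_*$ as $\eta\to0$. We take $\eta$ so small that they avoid the supports of $\omega_i$, $\zeta_i$ and the elements of $N$, and that $\{\dist(\cdot,T)\leq\eta\}\subset B$. An admissible set is \emph{tame} if it is a finite disjoint union of points, $C^1$ arcs and closed discs. In that case, $D\setminus K$ and $B\setminus K$ are connected.

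We say that $w\in X_K$ is \emph{$K$-critical} if $\ell_0(w)=1$ and
$$R'(w)=\mu_0\ell_0+\mu_1\ell_1\quad\text{on }X_K.$$
Necessarily $\mu_i=R'(w)\zeta_i$, and these numbers are small when $w$ is close to $u_0$. Hence there is a neighborhood $\UU$ of $u_0$ in $W_0^{1,p}(D)$ in which every $K$-critical function solves \eqref{eq} in $D\setminus K$, with $V$ and $R(w)$ in $[\lambda_0/2,2\lambda_0]$ and a locally Lipschitz right-hand side.

If moreover $K$ is tame, then $\nabla w\neq0$ almost everywhere in $D\setminus K$, by Theorem \ref{ucp} and Lemma \ref{crit}. We then denote by $H_{K,w}$ the completion of $X_K$ for $\|\cdot\|_w$. Theorem \ref{poinc} and \eqref{H1} extend by density to $X_K$ and $H_{K,w}$.

Finally, for given $w$, we put
$$\mathcal J(v)=\int\big(|\nabla v|^p-R(w)|v|^p\big),\qquad\mathcal D_w(\varphi)=\mathcal J(w+\varphi)-\mathcal J'(w)\varphi.$$
Note that $\mathcal J(w)=0$ and that $\mathcal J'(w)$ is a positive multiple of $R'(w)$.

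\begin{lemma}\label{compact}
Let $w_j\in\UU$ be $K_j$-critical, with $w_j\to w$ in $W^{1,p}$ and $K_j\to S$. Assume one of the following:
\begin{itemize}
\item[(a)] $w_j=w$ and $K_j=S$ is tame. In this case, let $\mathcal G=H_{S,w}$.
\item[(b)] $w=u_0$, $S$ is a slit, and each closed segment in the relative interior of $S$ is a uniform limit of graphs $x=\gamma_j(y)$ contained in $K_j$. In this case, let $\mathcal G=\HH_S$.
\end{itemize}
Then the following hold along subsequences.
\begin{enumerate}
\item Let $\psi_j\in X_{K_j}$, or $\psi_j\in H_{K_j,w_j}$ if $K_j$ is tame, with $\|\psi_j\|_{w_j}$ bounded. Then $\psi_j$ converges to some $\varphi\in\mathcal G$ weakly in $H^1_{loc}(\{\nabla w\neq0\}\cap D\setminus S)$, and
$$P_{w_j}^{p/2-1}\psi_j\to P_w^{p/2-1}\varphi\quad\text{in }L^2.$$
For $\phi\in C_c^\infty(D\setminus S)$, both $Q_{w_j}(\psi_j,\phi)$ and $Q_w(\psi_j,\phi)$ tend to $Q_w(\varphi,\phi)$.
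\item Let $0\neq\varphi_j\in X_{K_j}$, with $\varphi_j\to0$ in $W^{1,p}$ and $\mathcal D_{w_j}(\varphi_j)\leq0$. Then suitable multiples of $\varphi_j$ converge as in (1) to some $\varphi\neq0$ with $Q_w(\varphi)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $w_j\to w$ in $C^1_{loc}(D\setminus S)$. This gives the weak limit $\varphi$, and $\|\varphi\|_w<\infty$. In case (a), the convergence is weak in $\mathcal G$.

In case (b), Lemma \ref{crit} and H\"older's inequality show that $\psi_j$ is bounded in $W^{1,q}_{loc}(D\setminus S)$ for some $q>1$. Let $a_j$ and $a$ be the weights in \eqref{H1} for $w_j$ and $u_0$. The functions $F_j=\sqrt{a_j}\,\psi_j\in H_0^1(D\setminus K_j)$ are bounded in $H^1$ and converge weakly to $\sqrt a\,\varphi$. On a segment as in (b),
$$\int F_j(0,y)^2\,dy\leq C\sup|\gamma_j|\to0.$$
Near $\partial D\cup\A$, away from the vertices, $a=\rho$ is positive and $C^1$. Hence $\varphi$ is locally $H^1$ there, with zero trace on $\partial D\cup S$. So $\varphi\in\HH_S$.

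In both cases, the statement on $Q$ follows. Now apply Theorem \ref{poinc} to $\psi_j-\phi$, with $\phi\in C_c^\infty(D\setminus S)$ and with $U$ a large compact subset of $\{\nabla w\neq0\}\cap D\setminus S$. We get
$$\limsup_j\int P_{w_j}^{p-2}(\psi_j-\phi)^2\leq C\eps(1+\|\phi\|_w^2)+C_\eps\|\varphi-\phi\|_w^2.$$
We let $\phi\to\varphi$, which is possible in case (b) by Lemma \ref{dense}, and then $\eps\to0$. This gives the convergence in $L^2$.

(2) Let $n_j^2=\|\varphi_j\|_{w_j}^2+\int|\nabla\varphi_j|^p$, and apply (1) to $\psi_j=\varphi_j/n_j$. The functions $n_j^{-2/p}\varphi_j=n_j^{1-2/p}\psi_j$ are bounded in $W^{1,p}$ and tend to $0$ almost everywhere. Hence $\int|\varphi_j|^p=o(n_j^2)$.

By Taylor's formula, the hypothesis reads
$$\int A_j\nabla\psi_j\cdot\nabla\psi_j\leq\int c_j\psi_j^2,$$
where $A_j$ and $c_j$ are the averages of $A(\nabla w_j+s\nabla\varphi_j)$ and $(p-1)R(w_j)|w_j+s\varphi_j|^{p-2}$ with respect to $2(1-s)\,ds$ on $[0,1]$. Since $c_j\leq C(|w_j|^{p-2}+|\varphi_j|^{p-2})$, the right-hand side tends to $(p-1)R(w)\int|w|^{p-2}\varphi^2$. Also, $A_j\to A(\nabla w)$ almost everywhere. Egorov's theorem and weak lower semicontinuity give $Q_w(\varphi)\leq0$.

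Finally, $A_j\geq c(|\nabla w_j|+|\nabla\varphi_j|)^{p-2}\mathrm{Id}$. If $\varphi=0$, then every term in the definition of $n_j^2$ is $o(n_j^2)$, which is absurd.
\end{proof}

\subsection{Reduction to one variable}

Since $Q<0$ on $N$, there is a closed ball $N_0\subset N$ about $0$ with the following property, after shrinking $\UU$. For $v\in\UU$, the function $\psi\mapsto R(v+\psi)$ has negative definite Hessian on $N_0$ and attains its maximum at an interior point $\psi(v)$. Put
$$\widetilde R(v)=\max_{\psi\in N_0}R(v+\psi).$$
This functional is $C^1$ and weakly lower semicontinuous. At a $K$-critical $w\in\UU$, we have $\psi(w)=0$, so $\widetilde R$ and $R$ agree there to first order.

Let $w\in\UU$ be $K$-critical and let $v\in\UU\cap X_K$ satisfy $\ell_0(v)=1$. The definition of $\mathcal D_w$ gives, for all $\psi\in N_0$,
\begin{equation}\label{compare}
\widetilde R(v)\leq R(w),\quad\mu_1\ell_1(v-w)\geq0\quad\Longrightarrow\quad\mathcal D_w(v+\psi-w)\leq0.
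\end{equation}

\begin{proposition}\label{reduce}
Let $\UU$ and then $\eta$ be small enough. For each admissible $K$ and $|t|\leq\eta$, there is exactly one $K$-critical function $w_{K,t}\in\UU$ with $\ell_1(w_{K,t})=t$. It depends continuously on $(K,t)$. The function $f_K(t)=R(w_{K,t})$ has derivative $g_K(t)=\mu_1$, which is continuous in $(K,t)$. Moreover,
\begin{equation}\label{min}
f_K(t)\leq\widetilde R(v)\quad\text{if }v\in\UU\cap X_K,\ \ell_0(v)=1,\ \ell_1(v)=t.
\end{equation}
\end{proposition}

\begin{proof}
We first claim that, if $w$ and $v$ are as above, with $\ell_1(v)=\ell_1(w)$ and $\widetilde R(v)\leq R(w)$, then $v-w\in N$. Otherwise, there are counterexamples with $K_j\to S_*$ and $v_j,w_j\to u_0$. Choose $\psi_j\in N$ with $\varphi_j=v_j+\psi_j-w_j\in N^\perp$. Then $\varphi_j\neq0$, and both $\psi_j$ and $\varphi_j$ tend to $0$. By \eqref{compare} and Lemma \ref{compact}, we obtain $0\neq\varphi\in\HH_{S_*}\cap N^\perp$ with $Q(\varphi)\leq0$ and $\ell_0(\varphi)=\ell_1(\varphi)=0$. This contradicts \eqref{kernel}. The claim and the strict concavity along $N$ give uniqueness and \eqref{min}.

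For existence, fix a closed ball $\mathcal B\subset\UU$ about $u_0$, and minimize $\widetilde R$ on
$$\{v\in\mathcal B\cap X_K\cap N^\perp:\ \ell_0(v)=1,\ \ell_1(v)=t\}.$$
For $(K,t)=(S_*,0)$, the claim shows that $u_0$ is the only minimizer. Suppose that $(K_j,t_j)\to(K,t)$, and that the limit problem has a unique minimizer $v$, interior to $\mathcal B$. We can approximate $v$ in $C_c^\infty(D\setminus K)$ and restore the constraints using $\zeta_0$, $\zeta_1$ and $N$. Hence the minima converge, and the minimizers $v_j$ converge weakly to $v$. The convergence is strong, because
$$R(v_j+\psi(v))\leq\widetilde R(v_j)\to R(v+\psi(v)).$$

In particular, for small $\eta$, every minimizer $v$ is close to $u_0$. Then $w=v+\psi(v)$ lies in $\UU$, and $R'(w)$ vanishes on $N$ and on $X_K\cap N^\perp\cap\ker\ell_0\cap\ker\ell_1$. So $w$ is $K$-critical. The minimizer is therefore unique, and the preceding argument gives continuity.

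By \eqref{min}, $f_K(t')\leq\widetilde R(w_{K,t}+(t'-t)\zeta_1)$ for $t'$ near $t$. Together with the same inequality with $t$ and $t'$ exchanged, this gives $f_K'=g_K$.
\end{proof}

We record two consequences. First, if $g_K(t)=0$, then $\mu_0=R'(w_{K,t})w_{K,t}=0$ as well. So $w_{K,t}$ is a critical point of $R$ on $X_K$, with critical value $f_K(t)$. Second, by uniqueness, if $K\cup F$ is admissible and $w_{K,t}=0$ on $F$, then
\begin{equation}\label{invisible}
w_{K\cup F,t}=w_{K,t},\qquad g_{K\cup F}(t)=g_K(t).
\end{equation}
Likewise, $w_{K,0}=u_0$ and $g_K(0)=0$ if $K\subset\A$.

\subsection{Points and arcs on the nodal line}

\begin{lemma}\label{positive}
The following holds if $\eta$ is small enough. Let $K$ be tame, $g_K(t)=0$ and $w=w_{K,t}$. Let $0\neq\varphi\in H_{K,w}$ satisfy $Q_w(\varphi,\cdot)=0$ and $\ell_0(\varphi)=0$. Then $\varphi$ has no zero in $\{\nabla w\neq0\}\cap B\setminus K$.
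\end{lemma}

\begin{proof}
Consider a sequence of such data with $\eta\to0$, normalized by $\int P_w^{p-2}\varphi^2=1$. The norms $\|\varphi\|_w$ are bounded, since $Q_w(\varphi)=0$. By Lemma \ref{compact}(1), a subsequence converges to a nonzero element of the kernel of $Q$ on $\HH_{S_*}$ on which $\ell_0$ vanishes. This is a multiple of $\varphi_0$. By elliptic estimates, the convergence is uniform near $\partial B$. Hence, for small $\eta$, we may assume that $\varphi>0$ near $\partial B$.

Testing with $\varphi^-1_B$ and using \eqref{small}, we see that $\varphi\geq0$ in $B\setminus K$. By Theorem \ref{ucp}, the set $O=\{P_w>0\}\cap B\setminus K$ is connected. By Lemma \ref{crit}, $|\nabla w|^{2-p}\in L^1_{loc}(O)$. Testing with $\zeta^2/(\varphi+\eps)$, where $\zeta\in C_c^\infty(O)$, gives
$$\int\zeta^2|\nabla w|^{p-2}|\nabla\log(\varphi+\eps)|^2\leq C_\zeta.$$
So $\nabla\log(\varphi+\eps)$ is bounded in $L^1_{loc}(O)$ as $\eps\to0$. By Poincar\'e's inequality, $\varphi>0$ almost everywhere in $O$. Where $\nabla w\neq0$, the strong maximum principle gives $\varphi>0$ at every point.
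\end{proof}

We now fix $\eta$. The next proposition is the source of the splitting.

\begin{proposition}\label{dichotomy}
Let $K$ be tame, $|t_0|<\eta$, $g_K(t_0)=0$ and $w=w_{K,t_0}$. Let $F\subset\{w=0\}\cap B\setminus K$ be compact, with $K\cup F$ admissible.
\begin{enumerate}
\item If the index of $Q_w$ on $X_K$ exceeds $\dim N$ and $F$ is finite, then $t_0$ is a strict local maximum of $f_{K\cup F}$.
\item If this index is at most $\dim N$ and $F$ has positive length, then $t_0$ is a strict local minimum of $f_{K\cup F}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $Q_w$ is negative definite on $N$.

(1) Points have capacity zero, and $\nabla w$ is bounded near $F$. So the index of $Q_w$ on $X_{K\cup F}$ also exceeds $\dim N$. Hence there is $\varphi\in X_{K\cup F}$, $Q_w$-orthogonal to $N$, with $Q_w(\varphi)<0$. Subtracting a multiple of $w$, we may assume that $\ell_0(\varphi)=0$. The restriction of $R$ to $w+\R\varphi+N$ has a strict local maximum at $w$. By \eqref{min} and \eqref{invisible}, for small $\eps\neq0$,
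$$f_{K\cup F}(t_0+\eps\ell_1(\varphi))\leq\widetilde R(w+\eps\varphi)<R(w)=f_{K\cup F}(t_0).$$
This forces $\ell_1(\varphi)\neq0$ and proves (1).

(2) Suppose that $t_j\to t_0$, with $t_j\neq t_0$ and $f_{K\cup F}(t_j)\leq f_{K\cup F}(t_0)$. Choose $\psi_j\in N$ such that $\varphi_j=w_{K\cup F,t_j}+\psi_j-w$ is $Q_w$-orthogonal to $N$. Then $\varphi_j\neq0$ and $\varphi_j\to0$, and $\mathcal D_w(\varphi_j)\leq0$ by \eqref{compare}.

Case (a) of Lemma \ref{compact} gives $0\neq\varphi\in H_{K,w}$, $Q_w$-orthogonal to $N$, with $Q_w(\varphi)\leq0$ and $\ell_0(\varphi)=0$. By the assumption on the index, $Q_w(\varphi,\cdot)=0$. Each $\varphi_j$ vanishes on $F$, so $\varphi$ vanishes quasi-everywhere on $F\cap\{\nabla w\neq0\}$. By Theorem \ref{ucp}, this set has positive capacity. This contradicts Lemma \ref{positive}.
\end{proof}

\subsection{The initial family}

Fix numbers $y_1>y_2>\cdots$ with limit $y_\infty$, such that $T_1$ lies in the relative interior of $T$, where $T_j=\{0\}\times[y_\infty,y_j]$.

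As long as $K\setminus T$ stays away from $T_j$, the functions $w_{K,t}$ have uniformly H\"older continuous gradients on each side of $T_j$, by odd reflection. In particular, their two one-sided derivatives $\partial_xw_{K,t}$ on $T_j$ depend continuously on $(K,t)$.

\begin{proposition}\label{initial}
There exist a compact interval $I\subset(-\eta,\eta)$, a constant $c_0>0$, and a continuous family of tame sets $K(s)$, $0\leq s\leq1$, with the following properties.
\begin{enumerate}
\item $g_{K(s)}<0$ at both endpoints of $I$.
\item $\max_Ig_{K(0)}>c_0$ and $\max_Ig_{K(1)}<0$.
\item The sets $K(s)\setminus T$ stay away from $T$, and for $t\in I$, both one-sided derivatives $\partial_xw_{K(s),t}$ are positive on $T_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a segment $\{0\}\times Y$ contained in $\{0<\dist(\cdot,T)<\eta\}$. Let $b\in(0,\eta)$ be small and let $0\leq\tau\leq b$. Near this segment, the nodal set of $w_{S^b,\tau}$ is a graph $x=\gamma_\tau(y)$. It depends continuously on $\tau$, satisfies $\gamma_0=0$, and tends uniformly to $0$ with $b$. For a finite nonempty set $Y_0\subset Y$, define
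$$K(s)=S^b\cup\{(\gamma_\tau(y),y):\ y\in Y,\ \dist(y,Y_0)\leq s|Y|\}.$$
Thus $K(0)\setminus S^b$ is finite, while $K(1)$ contains the whole graph. As $b\to0$, all limits of these sets lie in $\A$. Hence $w_{K(s),t}\to u_0$ uniformly for $|t|\leq b$, and (3) holds for small $b$ if $I\subset[-b,b]$.

We claim that, for small $b$ and distinct $t,t'\in[-b,b]$,
\begin{equation}\label{convex}
g_{K(1)}(t)\,(t'-t)\geq0\quad\Longrightarrow\quad f_{K(1)}(t')>f_{K(1)}(t).
\end{equation}
If not, we let $b\to0$ and apply \eqref{compare} to $w=w_{K(1),t}$ and $v=w_{K(1),t'}$, choosing $\psi$ with $v+\psi-w\in N^\perp$. Lemma \ref{compact}, with $S=S_*\cup(\{0\}\times Y)$, and \eqref{kernel} then give a nonzero multiple of $\varphi_0$ that vanishes on $\{0\}\times Y$. This contradicts Proposition \ref{slit}.

Fix $b$. Applying \eqref{convex} twice, we see that
\begin{equation}\label{left}
g_{K(1)}(\tau)\leq0\quad\Longrightarrow\quad g_{K(1)}<0\ \text{ on }[-b,\tau).
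\end{equation}

First take $\tau=0$. By \eqref{left}, $g_{K(1)}(-b)<0$. We choose $Y_0$ so dense in $Y$ that $g_{K(s)}(-b)<0$ for all $s$. By Propositions \ref{slit}(3) and \ref{dichotomy}(1), both $f_{S^b}$ and $f_{K(0)}$ have a strict local maximum at $0$. So $g_{K(0)}$ is positive somewhere in $(-b,0)$, and there are arbitrarily small $\tau>0$ with $g_{S^b}(\tau)<0$.

Take such a $\tau$, small enough to preserve the inequalities for $g_{K(s)}(-b)$ and $g_{K(0)}$, and let $I=[-b,\tau]$. By \eqref{invisible}, $g_{K(s)}(\tau)<0$ for all $s$. Together with \eqref{left}, this gives (1) and (2).
\end{proof}

\subsection{Splitting the zeros}

We use the Poincar\'e--Miranda theorem \cite{Mi}: a continuous map $\Phi:[0,1]^k\to\R^k$ has a zero if, for each $i$, the component $\Phi_i$ is $\leq0$ on one of the two faces orthogonal to the $i$-th axis and $\geq0$ on the other.

Enumerate the finite binary words as $e_1=\emptyset,e_2,\dots$, in order of length, and put $I_\emptyset=I$. Numbers $\theta_1,\theta_2,\ldots\in[0,1]$ define points $t_j$ and closed intervals as follows. If $I_{e_j}=[t^-,t^+]$, then
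$$t_j=(1-\theta_j)t^-+\theta_jt^+,\qquad I_{e_j0}=[t^-,t_j],\qquad I_{e_j1}=[t_j,t^+].$$
For small $d>0$, let
$$\Gamma_j(d)=\{\dist(\cdot,T)=d,\ y\geq y_j\}.$$
This arc goes from $(-d,y_j)$ to $(d,y_j)$ around the upper end of $T$.

We construct by induction cubes $\mathcal C_j$ and continuous families of tame sets $K_j(\pi)$, $\pi\in\mathcal C_j$. We start from $\mathcal C_0=[0,1]$ and $K_0(s)=K(s)$. At step $j$, the new coordinates are $\theta_j$ and finitely many points $z_{j,i}\in\Gamma_j(d_{j,i})$. The set $K_j$ is the union of $K_{j-1}$ and small closed discs centered at these points.

On $\mathcal C_j$, with $g=g_{K_j(\pi)}$, consider the system
\begin{equation}\label{system}
\left\{\begin{aligned}
&\max_Ig=0,\\
&\max_{I_{e_k0}}g-\max_{I_{e_k1}}g=0,&&1\leq k\leq j,\\
&w_{K_{k-1}(\pi),t_k}(z_{k,i})=0,&&1\leq k\leq j,\ \text{all }i.
\end{aligned}\right.
\end{equation}
We require the following, with constants $c_k>0$ that do not depend on $j$.
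\begin{itemize}
\item[$(A_j)$] The properties in Proposition \ref{initial} hold for $K_j(\pi)$, for all values of the coordinates other than $s$, with $T_{j+1}$ in place of $T_1$.
\item[$(B_j)$] For $k\leq j$, all $\pi$ and all $t\in I$, the function $w_{K_{k-1}(\pi),t}$ is negative at the left end and positive at the right end of each $\Gamma_k(d_{k,i})$.
\item[$(C_j)$] Every solution of \eqref{system} satisfies $g(t_k)<-c_k$ for $k\leq j$.
\end{itemize}

Under $(A_j)$ and $(B_j)$, the system has a solution. Indeed, the first equation has the required signs at $s=0$ and $s=1$, and those in the last line have them by $(B_j)$. The $k$-th difference of maxima is $\leq0$ for $\theta_k=0$ and $\geq0$ for $\theta_k=1$, since one of the two intervals is then contained in the other.

Suppose that step $j-1$ is complete. We choose a small $\eps>0$, then a large integer $l$, and finally the radius of the discs.

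\emph{Choice of $\eps$.} Let $Z=\{0<\dist(\cdot,T)\leq3\eps,\ y\geq y_j-\eps\}$. We require that $3\eps<\min(\eta,1/j,y_j-y_{j+1})$ and that $Z$ miss all the sets $K_{j-1}(\pi)$. By $(A_{j-1})$, we can arrange that the signs in $(B_j)$ hold on $\Gamma_j(d)$ for all $d\leq2\eps$.

Adding a compact subset of $Z$ moves $K_{j-1}(\pi)$ by at most $3\eps$ in the Hausdorff metric. By Proposition \ref{reduce}, this changes $g$, and the derivatives $\partial_xw$ on $T_{j+1}$, by a uniformly small amount. Since $\mathcal C_{j-1}$ is compact, we can therefore choose $\eps$ so that any such addition gives $(A_j)$ and preserves the conclusion of $(C_{j-1})$.

\emph{Choice of $l$.} Put $d_{j,i}=\eps(1+i/l)$ for $0\leq i\leq l$. For the moment, let $K_j=K_{j-1}\cup F$, where $F=\{z_{j,0},\dots,z_{j,l}\}$. We claim that, for large $l$, every solution of \eqref{system} satisfies $g(t_j)<0$.

Suppose not. Since $g\leq0$ on $I$, there are solutions with $g(t_j)=0$ for a sequence $l\to\infty$. Denote by $K^l,F^l,t^l$ the corresponding $K_{j-1}(\pi),F,t_j$, and let $w^l=w_{K^l,t^l}$. The function $w^l$ vanishes on $F^l$, so $g_{K^l}(t^l)=0$ by \eqref{invisible}. By $(A_{j-1})$, the point $t^l$ is interior to $I$. As $f_{K^l\cup F^l}$ is nonincreasing on $I$, it has no strict local maximum at $t^l$. By Proposition \ref{dichotomy}(1), the index of $Q_{w^l}$ on $X_{K^l}$ is at most $\dim N$.

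Pass to a subsequence along which the parameters in $\mathcal C_{j-1}$ converge, $t^l\to t_0$ and $F^l\to F^\infty$. Then $K^l$ tends to a tame set $K$, and $w^l\to w=w_{K,t_0}$. We have $g_K(t_0)=0$, so $t_0$ is interior to $I$. The index of $Q_w$ on $X_K$ is at most $\dim N$, because a finite-dimensional negative subspace of $C_c^\infty(D\setminus K)$ remains negative for $Q_{w^l}$ when $l$ is large.

The set $F^\infty\subset Z$ lies in $\{w=0\}$. It has positive length, since the Lipschitz function $\dist(\cdot,T)$ maps it onto $[\eps,2\eps]$. By Proposition \ref{dichotomy}(2), $t_0$ is a strict local minimum of $f_{K\cup F^\infty}$. But this function is a limit of nonincreasing functions on $I$. This contradiction proves the claim.

\emph{Choice of the radius.} Fix $l$. By compactness of $\mathcal C_j$, the claim persists when the points $z_{j,i}$ are replaced by closed discs of small enough radius. We take this radius less than $\eps/(3l)$, so that the discs are disjoint and contained in $Z$. The solutions of \eqref{system} form a compact set, so $g(t_j)<-c_j$ on it for some $c_j>0$. This completes step $j$.

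\subsection{End of the proof}

For each $j$, choose a solution $\pi^j\in\mathcal C_j$ of \eqref{system}. Along a diagonal subsequence, every coordinate converges. Let $\pi$ be the limit, and put $K=\bigcup_jK_j(\pi)$. The discs added at step $j$ lie within $1/j$ of $T$. Hence $K$ is admissible and $K_j(\pi^j)\to K$. The discs are disjoint and accumulate only on $T$, so $D\setminus K$ is a domain.

Write $f=f_K$ and $g=g_K$, and let $I_e$ and $t_k$ correspond to $\pi$. Passing to the limit in \eqref{system} and $(C_j)$, we obtain
$$\max_{I_e}g=0\ \text{ for every word }e,\qquad g(t_k)\leq-c_k\ \text{ for every }k.$$
Each infinite binary sequence determines nested intervals $I_e$, and their intersection contains a zero of $g$. Zeros $t,t'$ coming from two different sequences lie on opposite sides of some $t_k$. Since $f'=g\leq0$ on $I$ and $g(t_k)<0$, we have $f(t)\neq f(t')$. Therefore the compact set
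$$\{f(t):\ t\in I,\ g(t)=0\}$$
is uncountable, and so it contains a Cantor set. All its elements are critical values of $R$ on $W_0^{1,p}(D\setminus K)$.

If $n=2$, then $\sigma=1$, and these values belong to $\Spec_p(D\setminus K)$. If $n\geq3$, let
$$\Omega=\{(x,x')\in\R\times\R^{n-1}:\ (x,|x'|)\in D\setminus K\}.$$
This is a bounded domain. If $g(t)=0$, the function $w_{K,t}(x,|x'|)$ lies in $W_0^{1,p}(\Omega)$. Averaging test functions over rotations of $x'$ shows that it solves \eqref{eigen} with $\lambda=f(t)$. This proves Theorem \ref{main}. \qed

\end{document}
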